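\documentclass{article}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}

\begin{document}

\title{Classical Sampling of Short-Time and Strongly Observed Quantum Dynamics in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the measurement statistics of a product state evolved by a local Hamiltonian can be sampled classically in polynomial time, with inverse polynomial error in total variation, up to an evolution time independent of the number of spins. The result holds on every graph of bounded degree, for summable power-law interactions, and for arbitrary adaptive one-spin measurements. Unless $\mathrm{BPP}=\mathrm{BQP}$, the complexity of sampling therefore changes at a finite nonzero time. In the same regime, measurements cannot create long-range entanglement. The method also samples, for arbitrarily long evolutions, the measurement record of a spin system under sufficiently strong unsharp or diffusive observation. It rests on the linearity and the mean square normalization of the a posteriori amplitudes of quantum filtering theory, and it reduces each sampling step to least squares problems of polynomial size.
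\end{abstract}

\section{Introduction}

The basic experiment of analog quantum simulation prepares $n$ spins in a product state, lets them interact for a time $t$, and measures each of them. Its result $x=(x_1,\dots,x_n)$ has the distribution
\begin{equation}
p(x)=|\langle x|e^{-\ii Ht}|\varphi_1\otimes\dots\otimes\varphi_n\rangle|^2,
\qquad H=\sum_X H_X, \label{1.1}
\end{equation}
where $H_X$ acts on a set $X$ of at most $k$ spins. At $t=0$ this is a product distribution. A constant time later it can be out of classical reach. The Ising interaction $J\sum Z_iZ_j$ on the square lattice produces at $Jt=\pi/4$ the cluster state, on which adaptive one-spin measurements perform any quantum computation \cite{RB}. Even with fixed bases, sampling at constant time is hard under plausible conjectures \cite{GWD,BV}.

The change in the complexity of sampling with $t$ was proposed in \cite{DF} as a kind of dynamical phase transition. Bao, Block and Altman \cite{BBA} predicted a related transition for random dynamics: only after a finite critical time can two distant spins be entangled by measuring all the others. Both pictures raise the same problem. Does the easy phase exist for general interactions? That is, is there a $t_*>0$, independent of $n$, up to which (\ref{1.1}) can always be sampled in polynomial time?

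To our knowledge this has been open beyond one dimension, where matrix product methods apply \cite{Os}. The closest results are the cluster expansions of Wild and Alhambra \cite{WA} and of Mann and Minko \cite{MM}, which compute such quantities as the return amplitude at short times. Samplers are known for shallow circuits having an outcome of inverse polynomial probability \cite{BGLp}, for diagonal gates with restricted measurements \cite{AGTV}, and for special random architectures \cite{Na}. A quasipolynomial sampler is known when the output is assumed to be approximately Markov \cite{ZLJG}.

The obstacle is already visible for $H=\sum J_{ij}\sigma^x_i\sigma^x_j$ and $\varphi_i=|0\rangle$. The amplitude for flipping an even set $S$ of spins is
\begin{equation}
(-\ii t)^{|S|/2}\sum_{\text{perfect matchings }\pi\text{ of }S}\ \prod_{\{i,j\}\in\pi}J_{ij}
+O(t^{|S|/2+1}). \label{1.2}
\end{equation}
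A typical $S$ contains a positive fraction of the spins. There is then no term of order zero to expand around, and the amplitudes may nearly vanish by interference. Conditional probabilities thus have small denominators, which an expansion uniform in $x$ does not control.

A similar difficulty occurs for observed dynamics. Frequent projective measurements, or entanglement breaking noise, cut a circuit into small pieces and so make it simulable \cite{AB,TC}. Unsharp measurements are expected to produce an analogous phase \cite{SRS}. But their reduction operators are invertible and cut nothing, so the percolation picture does not apply \cite[Sec.~7.1.3]{HM}. If the measurement record is part of the output, one cannot replace them by projective measurements having the same average effect.

We settle both problems with the central idea of Belavkin's theory of measurement \cite{Be}. He couples the system unitarily to a sequence of meters and describes it, given the readings $y$, by an unnormalized vector $\chi(y)$. This vector obeys a \emph{linear} equation, solved by a binomial sum over the interaction events. It is normalized in \emph{mean square}, and $\|\chi(y)\|^2$ is the density of the readings. We observe that the partial sums of such an expansion satisfy local linear equations and small mean square bounds, and that these two properties almost determine the a posteriori state of a few spins. The error contains the small denominator $\|\chi(y)\|^2$ exactly once, so that it cancels against the output density. For terms of norm at most $J$, with each spin in at most $\Delta$ terms, this gives
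\[
t_*=\frac{1}{6k\Delta J}.
\]

Four further ideas come from elsewhere. The reduction of sampling to ratios of amplitudes is due to Bravyi, Gosset and Liu \cite{BGL}. Exchanging a cluster between two copies of a system is van den Berg's argument for the uniqueness of Gibbs measures \cite{vdB}. Turning such a comparison into an optimization problem of polynomial size follows Moitra \cite{Mo}. The last two arguments rely on positive weights, whereas ours are complex. The cancellation of the output density against an exterior square was used for quantum trajectories in \cite{BFPP}.

We first set up one model that covers both problems and construct its sampler (Theorems 1 and 2). We then apply it to short times (Theorems 3 and 4) and to strong observation (Theorems 5 and 6).

\section{Linear Reduction Model}

Let $Q=\{0,\dots,q-1\}$ and let $\mathcal H=(\mathbb C^q)^{\otimes n}$ have the basis $|x\rangle$, $x\in Q^n$. The integers $q,k\geqslant2$ are fixed. A \emph{circuit} consists of a product unit vector $\chi_0$ and a sequence of $m$ operations of two kinds.

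A \emph{meter} on spin $i$ is given by unit vectors $f_c$, $c\in Q$, in the $L^2$-space of its readings. It produces a new reading $y'$ and acts by
\begin{equation}
\chi_j(y,y')=G(y')\chi_{j-1}(y),\qquad G(y')=\sum_{c\in Q}f_c(y')\,|c\rangle\langle c|_i, \label{2.1}
\end{equation}
where $y$ denotes the earlier readings. It is \emph{sharp} if $y'\in Q$ and $f_c(y')=\delta_{cy'}$. A \emph{gate} is a unitary $U(y)$ on a fixed set of at most $k$ spins, and acts by $\chi_j(y)=U(y)\chi_{j-1}(y)$. Its dependence on $y$ allows for feedback.

We write $\dd y$ for the product of the reference measures of the meters and put $\|\chi\|_2^2=\int\|\chi(y)\|^2\dd y$. Both kinds of operation are isometries for this norm. Hence
\begin{equation}
\mathrm P_j(x,\dd y)=|\langle x|\chi_j(y)\rangle|^2\,\dd y \label{2.2}
\end{equation}
is a probability measure. To \emph{sample with error $\delta$} means to produce $(x,y)$ whose law is within $\delta$ of $\mathrm P_m$ in total variation. By the Schwarz inequality, changing the unit vector $\chi_m$ by $\delta$ in the norm $\|\cdot\|_2$ changes $\mathrm P_m$ by at most $\delta$.

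We count arithmetic operations, evaluations of the functions that define the circuit, and draws from $|f_c|^2$ or from explicit finite distributions. The bit complexity is discussed after Theorem 2.

\begin{proposition}[gate-by-gate sampling \cite{BGL}]
Let $(x,y)$ have the law $\mathrm P_{j-1}$. If operation $j$ is a meter on spin $i$, append a reading drawn from $|f_{x_i}|^2$. If it is a gate on $X$, keep $y$ and $b=(x_i)_{i\notin X}$, and replace $(x_i)_{i\in X}$ by $a\in Q^X$ drawn with probability proportional to $|\langle a,b|\chi_j(y)\rangle|^2$. The result has the law $\mathrm P_j$.
\end{proposition}

\begin{proof}
For a meter this is (\ref{2.1}). A unitary on $X$ preserves $\sum_a|\langle a,b|\chi(y)\rangle|^2$. Thus $(b,y)$ has the same law under $\mathrm P_{j-1}$ and $\mathrm P_j$, and $a$ is drawn from its conditional law under $\mathrm P_j$.
\end{proof}

We therefore need only the direction of the vector $a\mapsto\langle a,b|\chi_j(y)\rangle$, for typical $(b,y)$. To find it we give the circuit a geometry. Divide the operations into consecutive nonempty \emph{rounds}, and for each round partition the spins into blocks of size at most $k$. A block together with its round is called a \emph{tile}. Declare some of the gates to be \emph{couplings}, and require every other gate to act within one tile. Tiles are joined by \emph{cells} of two types.

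\begin{enumerate}
\item A \emph{coupling cell} consists of all couplings of one round that have a given support $X$. It touches the tiles of that round which meet $X$. It is \emph{switched off} by replacing all its couplings by $I$.
\item A \emph{wire cell} is the passage of one spin $i$ from a round to the next. It touches the two tiles that contain $i$ in these rounds. It is equipped with a guess $\hat x(y)\in Q$, depending on the readings up to that moment. It is \emph{switched off} by inserting $|\hat x(y)\rangle\langle\hat x(y)|_i$ between the two rounds.
\end{enumerate}

Every cell touches at most $k$ tiles, and the number $M$ of cells is at most $(n+1)m$. The first $j$ operations form a circuit of the same kind, with no wire cells after its last round.

For a set $\beta$ of cells of this truncated circuit, let $\chi_j[\varnothing,\beta]$ be the vector obtained by switching off the cells of $\beta$. For $\sigma$ disjoint from $\beta$ put
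\[
\chi_j[\sigma,\beta]=\sum_{\tau\subseteq\sigma}(-1)^{|\tau|}\chi_j[\varnothing,\beta\cup\tau].
\]
We say that the cells of $\sigma$ are \emph{on}, those of $\beta$ are \emph{off}, and the others are \emph{free}. For a free cell $v$ the definition gives
\begin{equation}
\chi_j[\sigma,\beta]=\chi_j[\sigma,\beta\cup\{v\}]+\chi_j[\sigma\cup\{v\},\beta]. \label{2.3}
\end{equation}

Let $0<s<1$. We call a circuit \emph{$s$-dilute} if it is supplied with numbers $\theta_v>0$ such that
\begin{equation}
\|\chi_j[\sigma,\beta]\|_2\leqslant\prod_{v\in\sigma}\theta_v
\qquad\text{for all }j,\sigma,\beta, \label{2.4}
\end{equation}
and such that the numbers $\kappa_v=\theta_v(2+\theta_v)$ satisfy
\begin{equation}
\sum_{v\text{ touching }T}\kappa_v^{\,s}\leqslant\frac1{ek}
\qquad\text{for every tile }T. \label{2.5}
\end{equation}
Note that (\ref{2.4}) is a mean square condition. Nothing is required of individual outcomes.

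\begin{proposition}
Consider a product of contractions, some of which are couplings $U_l$ with $\|U_l-I\|\leqslant\ell_l$. If a set $\sigma$ of coupling cells is on and a disjoint set of coupling cells is off, the resulting operator has norm at most
\[
\prod_{v\in\sigma}\Bigl(\prod_{l\in v}(1+\ell_l)-1\Bigr).
\]
\end{proposition}

\begin{proof}
Write $U_l=I+L_l$ for the couplings in the cells of $\sigma$, and expand the chronological product. The terms are labelled by the set of indices $l$ at which $L_l$ is chosen. Switching off $v$ keeps the terms with no such index in $v$. By inclusion and exclusion, the alternating sum keeps exactly the terms with at least one index in each $v\in\sigma$. Each term has norm at most the product of its $\ell_l$, since all other factors are contractions. Summing these products gives the bound.
\end{proof}

\section{Local Equations for the Reduced Amplitudes}

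Let the circuit be $s$-dilute. Fix a step $j$, a set $X$ of at most $k$ spins, and a threshold $0<\zeta\leqslant1$. Add to the cells of the truncated circuit a root $o$, which touches the tiles of the current round that meet $X$. Two of these objects are \emph{adjacent} if they touch a common tile. A set $C$ of cells is \emph{rooted} if $C\cup\{o\}$ is connected. Let $\partial C$ be the set of cells outside $C$ adjacent to $C\cup\{o\}$, and put $\kappa(C)=\prod_{v\in C}\kappa_v$.

Order the cells arbitrarily. We build a binary tree whose nodes are pairs $\nu=(C,B)$ with $C$ rooted and $B\subseteq\partial C$, starting from the top node $*=(\varnothing,\varnothing)$.

\begin{enumerate}
\item If $\kappa(C)<\zeta$, the node is an \emph{open leaf}.
\item Otherwise, if $B=\partial C$, it is a \emph{closed leaf}.
\item Otherwise, let $v$ be the first cell of $\partial C\setminus B$. The node has the children $\nu0=(C,B\cup\{v\})$ and $\nu1=(C\cup\{v\},B)$.
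\end{enumerate}

\begin{proposition}
The tree has at most $1+2e(M+1)\zeta^{-s}$ nodes, each with $|C|\leqslant1+\ln(1/\zeta)$, and
\begin{equation}
\sum_{(C,B)\ \mathrm{open}}\kappa(C)\leqslant e\,\zeta^{1-s}. \label{3.1}
\end{equation}
\end{proposition}

\begin{proof}
By (\ref{2.5}), the sum of $\kappa_v^s$ over the cells adjacent to a given cell, or to $o$, is at most $1/e$. For a vertex $w$ of the adjacency graph, consider its subtrees of height at most $h$ that are rooted at $w$ and whose other vertices are cells. Let $S_h(w)$ be the sum, over these subtrees, of the product of $\kappa_v^s$ over the vertices $v\neq w$. Then $S_0=1$, and by induction
\[
S_{h+1}(w)\leqslant\prod_{\text{cells }v\text{ adjacent to }w}\bigl(1+\kappa_v^sS_h(v)\bigr)\leqslant\exp(e\cdot e^{-1})=e.
\]
Every connected set has a spanning tree, so
\begin{equation}
\sum_{C\text{ rooted}}\kappa(C)^s\leqslant e. \label{3.2}
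\end{equation}

If neither of two nodes descends from the other, their sets $C$ differ, because the cell at which their paths separate belongs to only one of them. In particular, different open leaves have different $C$. For these sets $\kappa(C)\leqslant\zeta^{1-s}\kappa(C)^s$, and (\ref{3.1}) follows from (\ref{3.2}).

By (\ref{3.2}), at most $e\zeta^{-s}$ rooted sets have $\kappa(C)\geqslant\zeta$. The nodes with a given $C$ lie on one path, so there are at most $M+1$ of them. Every node other than $*$ is a child of a node with $\kappa(C)\geqslant\zeta$, which gives the count. Finally, $\kappa_v\leqslant1/e$, so $\kappa(C)\geqslant\zeta$ implies $|C|\leqslant\ln(1/\zeta)$.
\end{proof}

Now fix the readings $y$ and the values $b$ of the spins outside $X$. For a node $\nu=(C,B)$, $a\in Q^X$ and $\sigma\subseteq C$, define
\begin{equation}
A^{b,y}_\nu(a,\sigma)=\bigl\langle a,b\,\big|\,\chi_j[\sigma,B\cup(C\setminus\sigma)](y)\bigr\rangle. \label{3.3}
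\end{equation}
For any array $A$ with these indices, let $A_*$ denote the vector $a\mapsto A_*(a,\varnothing)$. Thus $A^{b,y}_*$ is the vector needed in Proposition 1. We introduce the seminorm
\begin{equation}
\begin{gathered}
N(A)^2=\sum_{\nu=(C,B)\text{ open}}\ \sum_{\sigma\subseteq C}\omega_C(\sigma)\sum_a|A_\nu(a,\sigma)|^2,\\
\omega_C(\sigma)=\prod_{v\in\sigma}(1+\theta_v^{-1})\prod_{v\in C\setminus\sigma}\theta_v.
\end{gathered} \label{3.4}
\end{equation}

\begin{proposition}
The array $A=A^{b,y}$ satisfies the following homogeneous linear equations. At every node $\nu=(C,B)$ branching on a cell $v$, for all $a$ and $\sigma\subseteq C$,
\begin{equation}
A_{\nu1}(a,\sigma)=A_{\nu0}(a,\sigma),\qquad
A_\nu(a,\sigma)=A_{\nu0}(a,\sigma)+A_{\nu1}(a,\sigma\cup\{v\}). \label{3.5}
\end{equation}
At every closed leaf $\nu=(C,\partial C)$ there is a number $z_\nu$ such that
\begin{equation}
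A_\nu(a,\sigma)=z_\nu\,w_C(a,\sigma)\qquad\text{for all }a\text{ and }\sigma\subseteq C. \label{3.6}
\end{equation}
The coefficients $w_C$ can be computed from $(b,y)$ in time $\mathrm{poly}(n,m)\,q^{O(k^2(|C|+1))}$. They depend on $b$ only through the spins in those tiles of the current round that are touched by $C\cup\{o\}$. Moreover,
\begin{equation}
\sum_b\int N(A^{b,y})^2\,\dd y\leqslant e\,\zeta^{1-s}. \label{3.7}
\end{equation}
\end{proposition}

\begin{proof}
In the first equation of (\ref{3.5}) both sides have the same cells on and the same cells off. The second equation is (\ref{2.3}).

At a closed leaf, let $\mathcal T$ be the set of tiles touched by $C\cup\{o\}$. For fixed $y$, the amplitude (\ref{3.3}) is a signed sum of contractions of tensor networks. Each initial vector $\varphi_i$, each final one-spin bra, each operator $G(y')$ and each gate other than a coupling belongs to a single tile. Hence only cells join different tiles.

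A cell that touches both $\mathcal T$ and its complement lies in $\partial C$, and so it is off. If it is a coupling cell, its gates are absent. If it is a wire cell, the wire is replaced by $\langle\hat x|$ in the earlier tile and $|\hat x\rangle$ in the later one. Each contraction is therefore the product of a contraction over $\mathcal T$ and a contraction over its complement. The latter is the same number $z_\nu$ for all $a$, all $\sigma$ and all terms of the signed sum, since the bra $\langle a|$ and the cells of $C$ involve only $\mathcal T$. This proves (\ref{3.6}), with $w_C$ the signed sum of the contractions over $\mathcal T$.

The set $\mathcal T$ has at most $k(|C|+1)$ tiles, so it contains at most $k^2(|C|+1)$ spins in any round. Each contraction over $\mathcal T$ is found by propagating a vector of these spins through the operations in their order, adding and removing spins at the cut wires. There are at most $q^k2^{|C|}$ such contractions. This gives the stated cost and the stated dependence on $b$.

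Finally, by (\ref{2.4}) an open leaf contributes to the left side of (\ref{3.7}) at most
\[
\sum_{\sigma\subseteq C}\omega_C(\sigma)\prod_{v\in\sigma}\theta_v^2
=\prod_{v\in C}(\theta_v^2+2\theta_v)=\kappa(C).
\]
It remains to apply (\ref{3.1}).
\end{proof}

The numbers $z_\nu$ involve the whole circuit and we cannot compute them. We treat them as unknowns. By a \emph{solution} we mean any complex array that satisfies (\ref{3.5}) and (\ref{3.6}) with the given $w_C$ and some numbers $z_\nu$.

\begin{theorem}
Any two solutions $A,A'$ with the same coefficients $w_C$ satisfy
\begin{equation}
\|A_*\otimes A'_*-A'_*\otimes A_*\|\leqslant2N(A)N(A'). \label{3.8}
\end{equation}
\end{theorem}

\begin{proof}
To each node $\nu=(C,B)$ attach the matrix
\[
F_\nu(a,a')=\sum_{\sigma\cup\sigma'=C}A_\nu(a,\sigma)A'_\nu(a',\sigma'),
\]
where $\sigma$ and $\sigma'$ may overlap. Thus $F_*=A_*\otimes A'_*$.

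Let $\nu$ branch on $v$. Substituting the second equation of (\ref{3.5}) into both factors gives four products. The one that contains $A_{\nu0}A'_{\nu0}$ sums to $F_{\nu0}$. By the first equation of (\ref{3.5}), the other three sum to $F_{\nu1}$: they correspond to $v$ lying in the first set only, in the second only, or in both. Hence $F_\nu=F_{\nu0}+F_{\nu1}$, and $F_*$ is the sum of $F_\nu$ over all leaves.

At a closed leaf,
\[
F_\nu(a,a')=z_\nu z'_\nu\sum_{\sigma\cup\sigma'=C}w_C(a,\sigma)w_C(a',\sigma'),
\]
and exchanging $\sigma$ with $\sigma'$ shows that this matrix is symmetric. Closed leaves therefore do not contribute to $F_*-F_*^{\top}$. In the Hilbert--Schmidt norm,
\begin{equation}
\|F_*-F_*^{\top}\|\leqslant2\sum_{\nu\text{ open}}\|F_\nu\|. \label{3.9}
\end{equation}

At an open leaf put $\xi_\sigma=\|A_\nu(\cdot,\sigma)\|$ and $\xi'_\sigma=\|A'_\nu(\cdot,\sigma)\|$. Then
\[
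\|F_\nu\|\leqslant\sum_{\sigma\cup\sigma'=C}\xi_\sigma\xi'_{\sigma'}=\xi^{\top}K^{\otimes C}\xi',
\qquad K=\begin{pmatrix}0&1\\1&1\end{pmatrix}.
\]
For $D_v=\mathrm{diag}(\theta_v,1+\theta_v^{-1})$ the matrices
\[
D_v-K=\begin{pmatrix}\theta_v&-1\\-1&\theta_v^{-1}\end{pmatrix},\qquad
D_v+K=\begin{pmatrix}\theta_v&1\\1&2+\theta_v^{-1}\end{pmatrix}
\]
are positive semidefinite. So $D_v^{-1/2}KD_v^{-1/2}$ is a contraction, and so is the tensor product of these matrices over $v\in C$. Since $\bigotimes_{v\in C}D_v$ has the diagonal entries $\omega_C(\sigma)$,
\[
\|F_\nu\|\leqslant\Bigl(\sum_\sigma\omega_C(\sigma)\xi_\sigma^2\Bigr)^{1/2}
\Bigl(\sum_\sigma\omega_C(\sigma)\xi_\sigma'^{\,2}\Bigr)^{1/2}.
\]
The Schwarz inequality for the sum in (\ref{3.9}) now gives (\ref{3.8}).
\end{proof}

Thus all solutions of small seminorm point in almost the same direction at the top node. The true array has small seminorm on average, so it is enough to find any one such solution.

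\begin{theorem}
An $s$-dilute circuit can be sampled with error $\delta$ in time polynomial in $n$, $m$ and $1/\delta$. The polynomial depends only on $q$, $k$ and $s$.
\end{theorem}

\begin{proof}
Let $\zeta$ be the largest power of $1/2$ with $\zeta^{1-s}\leqslant\delta/(4mq^{k/2})$. Draw $x$ from the product law $\mathrm P_0$ and follow Proposition 1, changing the step for a gate on $X$ as follows.

Build the tree and compute the coefficients $w_C$ for the current $(b,y)$. For each $a_0\in Q^X$, minimize $N(A')^2$ over the solutions with $A'_*(a_0)=1$, if there are any. A nonnegative quadratic form attains its minimum on an affine subspace, and a minimizer is found by solving the linear Lagrange equations. Let $A'$ be the minimizer with the smallest value among all $a_0$. Draw $a$ with probability $|A'_*(a)|^2/\|A'_*\|^2$. If no $a_0$ is feasible, leave $x$ unchanged. By Propositions 3 and 4, the size of these linear systems and the cost of their coefficients are polynomial in $n$, $m$ and $1/\zeta$.

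To estimate the error, let $A=A^{b,y}$. Under $\mathrm P_{j-1}$ the pair $(b,y)$ has the density $\|A_*\|^2$, so $A_*\neq0$ almost surely. Dividing $A$ by a coordinate of $A_*$ of largest modulus gives a competitor in the minimization. Therefore
\[
\frac{N(A')}{\|A'_*\|}\leqslant N(A')\leqslant q^{k/2}\frac{N(A)}{\|A_*\|}.
\]
Let $\phi\in[0,\pi/2]$ be the angle between the complex lines spanned by $A_*$ and $A'_*$. The left side of (\ref{3.8}) equals $\sqrt2\,\|A_*\|\|A'_*\|\sin\phi$, and hence
\begin{equation}
\sin\phi\leqslant\sqrt2\,q^{k/2}\,\frac{N(A)^2}{\|A_*\|^2}. \label{3.10}
\end{equation}
The exact and the computed laws of $a$ differ in total variation by at most $\sin\phi$, the trace distance between the two pure states. When we average (\ref{3.10}) over $\mathrm P_{j-1}$, the denominator cancels against the density. By (\ref{3.7}),
\[
\mathbb E\sin\phi\leqslant\sqrt2\,q^{k/2}e\,\zeta^{1-s}\leqslant\delta/m.
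\]

Let $\widetilde{\mathrm P}_j$ be the law produced after $j$ steps, and $\widetilde{\mathcal K}_j$ the transition kernel of step $j$ of the algorithm. We have shown that $\mathrm P_{j-1}\widetilde{\mathcal K}_j$ is within $\delta/m$ of $\mathrm P_j$; for meters the two coincide. Kernels contract total variation, so the distance between $\widetilde{\mathrm P}_j=\widetilde{\mathrm P}_{j-1}\widetilde{\mathcal K}_j$ and $\mathrm P_j$ grows by at most $\delta/m$ in each step.
\end{proof}

Note that no condition number enters. Suppose that the meters have finitely many readings, and that all data have rational real and imaginary parts computable in polynomial time. Then the algorithm only multiplies polynomially many given matrices and solves linear systems. Both can be done exactly with numbers of polynomial length, and the random draws can be made with exponentially small error. In this case Theorem 2 holds for a probabilistic Turing machine, with a cost polynomial also in the length of the input.

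\section{Hamiltonian Dynamics at Short Times}

We return to (\ref{1.1}). Let $\|H_X\|\leqslant J_X$, with $J_X>0$ for the terms that are present, and put $\Lambda=\sum_XJ_X$. By an \emph{adaptive measurement} we mean that spins are measured one at a time in a given order, each in an orthonormal basis which is an efficiently computable function of the earlier results.

For a time step $h\leqslant1/\Lambda$ we use the gates
\[
U_X=(I-\ii hH_X/2)(I+\ii hH_X/2)^{-1},
\]
which are rational when $h$ and $H_X$ are. They satisfy $\|U_X-I\|\leqslant hJ_X$ and $\|U_X-I+\ii hH_X\|\leqslant h^2J_X^2/2$. Hence, in any order of the factors,
\begin{equation}
\prod_XU_X=I-\ii hH+O(h^2\Lambda^2)=e^{-\ii hH}+O(h^2\Lambda^2) \label{4.1}
\end{equation}
in operator norm, with absolute constants.

\begin{theorem}
Suppose that for some fixed $s\in(0,1)$
\begin{equation}
\sum_{X\ni i,\ |X|\geqslant2}\bigl(e^{2tJ_X}-1\bigr)^s\leqslant\frac1{ek}
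\qquad\text{for every spin }i. \label{4.2}
\end{equation}
Then the results of any adaptive measurement of $e^{-\ii Ht}(\varphi_1\otimes\dots\otimes\varphi_n)$ can be sampled with error $\delta$ in time polynomial in $n$, $t\Lambda$ and $1/\delta$. In particular, this holds in the following cases.
\begin{enumerate}
\item[(a)] Each spin lies in at most $\Delta$ sets $X$ with $|X|\geqslant2$, these terms have $J_X\leqslant J$, and $t\leqslant1/(6k\Delta J)$. The polynomial depends only on $q,k,\Delta$.
\item[(b)] The spins lie in $\mathbb Z^d$, $k=2$, $J_{\{i,j\}}\leqslant J|i-j|^{-\alpha}$ with $\alpha>d$, and $Jt$ is at most a positive constant depending only on $d$ and $\alpha$. The polynomial depends only on $q,d,\alpha$.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply $L$ times the product (\ref{4.1}) with $h=t/L$. The error in the final vector is $O(t^2\Lambda^2/L)$, which is at most $\delta/2$ for a polynomially large $L$. Realize each measurement by a one-spin gate, depending on the earlier readings, followed by a sharp meter.

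Regard the whole circuit as a single round whose blocks are single spins, and declare the gates $U_X$ with $|X|\geqslant2$ to be the couplings. There are no wire cells, and there is one coupling cell for each such $X$. By Proposition 2, condition (\ref{2.4}) holds with
\[
\theta_X=(1+hJ_X)^L-1,\qquad \kappa_X=(1+\theta_X)^2-1\leqslant e^{2tJ_X}-1.
\]
Then (\ref{4.2}) gives (\ref{2.5}), and we apply Theorem 2 with error $\delta/2$.

In case (a), $2tJ\leqslant1/(3k\Delta)\leqslant1/6$. Since $e^u-1\leqslant1.09u$ on $[0,1/6]$,
\[
e^{2tJ}-1\leqslant\frac{0.364}{k\Delta}<\frac1{ek\Delta}.
\]
So (\ref{4.2}) holds for some $s<1$ depending only on $k\Delta$. In case (b), choose $s\in(d/\alpha,1)$. For $Jt\leqslant1/2$ the sum in (\ref{4.2}) is at most $(4Jt)^s\sum_{z\in\mathbb Z^d\setminus\{0\}}|z|^{-s\alpha}$, and this series converges.
\end{proof}

The restriction on time cannot be removed unless $\mathrm{BPP}=\mathrm{BQP}$. For nearest-neighbour interactions of qubits on the square lattice, Theorem 3 gives a sampler for $Jt\leqslant1/48$, whereas a sampler for $Jt=\pi/4$ would simulate every quantum computation \cite{RB}. The critical time for this class then lies between these two values.

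The order $1/(\Delta J)$ is optimal in the same sense, already for $k=3$. Let $\Delta$ be divisible by $4$. Attach to each edge $\{i,j\}$ of the square lattice $\Delta/4$ extra qubits $l$ in the state $|0\rangle$, with the terms $JZ_iZ_jZ_l$. Starting with the lattice qubits in $|+\rangle$, one obtains the cluster state, up to one-spin unitaries, at $t=\pi/(\Delta J)$.

Theorem 1 also proves the existence of the short-time phase predicted in \cite{BBA}, with no randomness in the interactions. Fix a spin $i$ and a set $D$ of other spins. A \emph{chain} from $i$ to $D$ is a sequence of interaction sets $X_1,\dots,X_l$, each of size at least two, such that $i\in X_1$, consecutive sets intersect, and $X_l$ meets $D$. Let $\lambda(i,D)$ be the largest value of $\prod_r(e^{2tJ_{X_r}}-1)$ over such chains, or zero if there are none. If every chain has at least $l$ sets, (\ref{4.2}) implies $\lambda(i,D)\leqslant(ek)^{-l/s}$.

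\begin{theorem}
Assume (\ref{4.2}), and let all spins outside $\{i\}\cup D$ be measured adaptively at time $t$. The a posteriori density matrix $\rho_i$ of spin $i$ satisfies
\begin{equation}
\mathbb E\sqrt{2(1-\mathrm{Tr}\,\rho_i^2)}\leqslant2e\,\lambda(i,D)^{1-s}. \label{4.3}
\end{equation}
Thus the mean concurrence between $i$ and $D$ decays exponentially with their distance in the interaction graph, uniformly in $n$, $|D|$ and the measurement bases.
\end{theorem}

\begin{proof}
Use the circuit of the preceding proof, with meters only on the measured spins. Take $j=m$, $X=\{i\}$ and any $\zeta\in(\lambda(i,D),1]$. A rooted set that touches a spin of $D$ contains a chain, so it has $\kappa(C)<\zeta$. Hence no closed leaf touches $D$.

Fix the readings $y$. The vector $u_b=A^{b,y}_*$ vanishes unless $b$ agrees with $y$ on the measured spins, so we consider only such $b$. They differ from each other only on $D$. By Proposition 4, their arrays are solutions with the same coefficients $w_C$. The probability of $y$ is $p(y)=\sum_b\|u_b\|^2$, and $p(y)\rho_i=\sum_b|u_b\rangle\langle u_b|$. Theorem 1 gives
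\[
2p(y)^2(1-\mathrm{Tr}\,\rho_i^2)=\sum_{b,b'}\|u_b\otimes u_{b'}-u_{b'}\otimes u_b\|^2
\leqslant4\Bigl(\sum_bN(A^{b,y})^2\Bigr)^2.
\]
Take square roots, sum over $y$ and use (\ref{3.7}). This bounds the mean concurrence for the circuit by $2e\zeta^{1-s}$. The equality just displayed shows that the mean concurrence is continuous in the state vector before the measurement. We may therefore let $L\to\infty$, and then let $\zeta$ decrease to $\lambda(i,D)$.
\end{proof}

\section{Strong Observation and Its Diffusive Limit}

We now let the evolution be arbitrarily long and observe it unsharply. Say that a meter has \emph{error at most $\varepsilon$} if it is supplied with a guess $\hat x(y')$ such that
\[
\int_{\hat x(y')\neq c}|f_c(y')|^2\,\dd y'\leqslant\varepsilon\qquad\text{for every }c\in Q.
\]
The meter followed by $I-|\hat x(y')\rangle\langle\hat x(y')|$ maps the vectors $|c\rangle$ to orthogonal vectors of squared norm at most $\varepsilon$. This operator therefore has norm at most $\sqrt\varepsilon$.

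\begin{theorem}
Let a product state pass through $T$ layers. Each layer consists of arbitrary gates on disjoint sets of at most $k$ spins, followed by a meter of error at most $1/(144k^4)$ on every spin. The supports of the gates are prescribed but arbitrary, and the gates may depend on earlier readings. Then all readings, jointly with a final measurement of all spins in the basis $|x\rangle$, can be sampled with error $\delta$ in time polynomial in $n$, $T$ and $1/\delta$.
\end{theorem}

\begin{proof}
Take the layers as rounds and the supports of the gates as blocks, with idle spins as singletons. There are only wire cells. A wire that is on, combined with the meter before it, has norm at most $\theta=1/(12k^2)$. All other factors are contractions, so (\ref{2.4}) holds with $\theta_v=\theta$. At most $2k$ wires touch a tile, and $\kappa_v\leqslant0.17/k^2<1/(2ek^2)$. So (\ref{2.5}) holds for some $s<1$ depending on $k$, and Theorem 2 applies.
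\end{proof}

In the diffusive limit each single meter is almost uninformative. Let $R|c\rangle=c|c\rangle$, and let $R_i$ be this operator on spin $i$. Continuous observation of all $R_i$ at rate $\gamma$ is described by the linear filtering equation \cite{Be}
\begin{equation}
\dd\chi(t)+\Bigl(\ii H+\frac\gamma2\sum_iR_i^2\Bigr)\chi(t)\,\dd t
=\sqrt\gamma\sum_iR_i\chi(t)\,\dd W_i(t). \label{5.1}
\end{equation}
Here the $W_i$ are independent Wiener processes under the reference measure. By It\^o's formula the evolution preserves the mean square norm. The joint law of the record $W$ on $[0,t]$ and of a final measurement $x$ has the density $|\langle x|\chi(t)\rangle|^2$.

\begin{theorem}
Let $\chi(0)$ be a product unit vector, let $\|H_X\|\leqslant J$, and let each spin lie in at most $\Delta$ terms of $H$, one-spin terms included. Put $\eta=1/(15k(\Delta+2))$ and suppose that
\begin{equation}
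\gamma\geqslant8J\eta^{-k-1}\ln(2/\eta^2). \label{5.2}
\end{equation}
Then for every $t>0$ and every positive integer $L_0$, the joint law of
\[
W(t/L_0),\ W(2t/L_0),\ \dots,\ W(t),\ x
\]
can be sampled with error $\delta$ in a number of operations polynomial in $n$, $L_0$, $\gamma t$ and $1/\delta$.
\end{theorem}

\begin{proof}
We first discretize time. Take $J_X=J$, so that $\Lambda\leqslant n\Delta J$, and put
\[
G(r,r')=\exp\sum_i\bigl\{\sqrt\gamma R_i(W_i(r')-W_i(r))-\gamma R_i^2(r'-r)\bigr\}.
\]
This is the propagator of (\ref{5.1}) for $H=0$. It satisfies
\[
\mathbb E\,G(r,r')^2=I,\qquad
\mathbb E\,G(r,r')=\exp\Bigl\{-\frac\gamma2(r'-r)\sum_iR_i^2\Bigr\}.
\]
On vectors depending on the record up to time $r$, it is thus an isometry. For $r'-r\leqslant h$ it differs from $I$ on such vectors by at most $g=\sqrt{\gamma nq^2h}$ in norm.

For any unit initial vector $\psi$, Duhamel's formula reads
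\[
\chi(r')=G(0,r')\psi-\ii\int_0^{r'}G(r,r')H\chi(r)\,\dd r.
\]
It gives first $\|\chi(r)-\psi\|_2\leqslant g+h\Lambda$ for $r\leqslant h$, and then
\[
\chi(h)=G(0,h)\psi-\ii hH\psi+O\bigl(h\Lambda(g+h\Lambda)\bigr)
\]
in mean square. By (\ref{4.1}), the vector $G(0,h)\prod_XU_X\psi$ has the same expansion. The exact and the approximate steps are isometries, so after $L=t/h$ steps the error is $O(t\Lambda(g+h\Lambda))$.

Put $t_0=\eta^{k+1}/(2J)$. Choose a polynomially large multiple $L$ of $L_0$ for which this error is at most $\delta/2$ and $h\leqslant\min(t_0/2,1/\Lambda)$. The approximate evolution is a circuit. Its meters have the Wiener increments as readings, with
\[
f_c(y')=\exp\{\sqrt\gamma\,cy'-\gamma c^2h\}
\]
relative to the centred Gaussian measure of variance $h$. Given $c$, a reading is Gaussian with mean $2\sqrt\gamma\,ch$ and variance $h$. The required values of $W$ are sums of readings.

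We now show that this circuit is dilute. Group the steps into rounds of $\lfloor t_0/h\rfloor$ steps, the last round being possibly shorter. A complete round has a duration $t_1\in[t_0/2,t_0]$. Take single spins as blocks, and declare all $U_X$ to be couplings. The factor of a coupling cell in Proposition 2 is then at most $e^{Jt_0}-1\leqslant\eta^{k+1}$.

As the guess for spin $i$ at the end of a round, take the element of $Q$ nearest to the sum of its readings in that round divided by $2\sqrt\gamma\,t_1$. If no coupling acts on $i$, its meters in the round compose to one meter. By the Gaussian tail bound and (\ref{5.2}), the error of that meter is at most $2e^{-\gamma t_1/2}\leqslant\eta^2$.

Fix the cells that are on and off, and consider the operator $V$ of one round together with its outgoing wires. Let $\sigma_0$ be its coupling cells that are on, $S$ the set of spins whose outgoing wires are on, and $E$ its free coupling cells that meet $S$. Then $|E|\leqslant\Delta|S|$. As in (\ref{2.3}), write
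\[
V=\sum_{\tau\subseteq E}V_\tau,
\]
where in $V_\tau$ the cells of $\tau$ are on and those of $E\setminus\tau$ are off.

At least $|S|-k(|\sigma_0|+|\tau|)$ spins of $S$ meet no cell of $\sigma_0\cup\tau$. All couplings of such a spin are off. It therefore splits off from $V_\tau$ as a tensor factor of norm at most $\eta$. Proposition 2 applies to the remaining factor, and we obtain
\[
\|V_\tau\|\leqslant\eta^{|S|-k(|\sigma_0|+|\tau|)}\,\eta^{(k+1)(|\sigma_0|+|\tau|)}
=\eta^{|S|+|\sigma_0|+|\tau|}.
\]
Since $(1+\eta)^\Delta\leqslant2$,
\[
\|V\|\leqslant\eta^{|S|+|\sigma_0|}(1+\eta)^{\Delta|S|}\leqslant(2\eta)^{|S|+|\sigma_0|}.
\]
The same bound holds for the last round of any truncation, where $S=\varnothing$. Multiplying over the rounds proves (\ref{2.4}) with $\theta_v=2\eta$.

At most $\Delta+2$ cells touch a tile, and
\[
\kappa_v\leqslant5\eta=\frac1{3k(\Delta+2)}<\frac1{ek(\Delta+2)}.
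\]
Hence (\ref{2.5}) holds for some $s<1$ depending only on $k$ and $\Delta$. Theorem 2, applied with error $\delta/2$, completes the proof.
\end{proof}

Note that the threshold (\ref{5.2}) depends neither on the number of spins nor on the duration of the observation. The numerical constants in Theorems 3, 5 and 6 have not been optimized. These theorems establish that the classically simulable phases exist, and do not locate their boundaries.

\begin{thebibliography}{99}

\bibitem{RB} Raussendorf,~R. and Briegel,~H.~J. A one-way quantum computer, \emph{Phys. Rev. Lett.}, \textbf{86} 5188, 2001.

\bibitem{GWD} Gao,~X., Wang,~S.-T., and Duan,~L.-M. Quantum supremacy for simulating a translation-invariant Ising spin model, \emph{Phys. Rev. Lett.}, \textbf{118} 040502, 2017.

\bibitem{BV} Bermejo-Vega,~J., Hangleiter,~D., Schwarz,~M., Raussendorf,~R., and Eisert,~J. Architectures for quantum simulation showing a quantum speedup, \emph{Phys. Rev. X}, \textbf{8} 021010, 2018.

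\bibitem{DF} Deshpande,~A., Fefferman,~B., Tran,~M.~C., Foss-Feig,~M., and Gorshkov,~A.~V. Dynamical phase transitions in sampling complexity, \emph{Phys. Rev. Lett.}, \textbf{121} 030501, 2018.

\bibitem{BBA} Bao,~Y., Block,~M., and Altman,~E. Finite-time teleportation phase transition in random quantum circuits, \emph{Phys. Rev. Lett.}, \textbf{132} 030401, 2024.

\bibitem{Os} Osborne,~T.~J. Efficient approximation of the dynamics of one-dimensional quantum spin systems, \emph{Phys. Rev. Lett.}, \textbf{97} 157202, 2006.

\bibitem{WA} Wild,~D.~S. and Alhambra,~\'A.~M. Classical simulation of short-time quantum dynamics, \emph{PRX Quantum}, \textbf{4} 020340, 2023.

\bibitem{MM} Mann,~R.~L. and Minko,~R.~M. Algorithmic cluster expansions for quantum problems, \emph{PRX Quantum}, \textbf{5} 010305, 2024.

\bibitem{BGLp} Bravyi,~S., Gosset,~D., and Liu,~Y. Classical simulation of peaked shallow quantum circuits, \emph{Proc. 56th ACM Symposium on Theory of Computing}, 2024.

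\bibitem{AGTV} Atallah,~S., Garn,~M., Tao,~Y., and Virmani,~S. Classically efficient regimes in measurement based quantum computation performed using diagonal two qubit gates and cluster measurements, arXiv:2307.01800, 2023.

\bibitem{Na} Napp,~J.~C., La~Placa,~R.~L., Dalzell,~A.~M., Brand\~ao,~F.~G.~S.~L., and Harrow,~A.~W. Efficient classical simulation of random shallow 2D quantum circuits, \emph{Phys. Rev. X}, \textbf{12} 021021, 2022.

\bibitem{ZLJG} Zhang,~Y.~F., Lee,~S., Jiang,~L., and Gopalakrishnan,~S. Classically sampling noisy quantum circuits in quasi-polynomial time under approximate Markovianity, arXiv:2510.06324, 2025.

\bibitem{AB} Aharonov,~D. and Ben-Or,~M. Polynomial simulations of decohered quantum computers, \emph{Proc. 37th IEEE Symposium on Foundations of Computer Science}, 1996.

\bibitem{TC} Trivedi,~R. and Cirac,~J.~I. Transitions in computational complexity of continuous-time local open quantum dynamics, \emph{Phys. Rev. Lett.}, \textbf{129} 260405, 2022.

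\bibitem{SRS} Szyniszewski,~M., Romito,~A., and Schomerus,~H. Entanglement transition from variable-strength weak measurements, \emph{Phys. Rev. B}, \textbf{100} 064204, 2019.

\bibitem{HM} Hamazaki,~R., Mochizuki,~K., Oshima,~H., and Fuji,~Y. An introduction to monitored quantum systems and quantum trajectories: spectrum, typicality, and phases, arXiv:2512.19922, 2025.

\bibitem{Be} Belavkin,~V.~P. A dynamical theory of quantum measurement and spontaneous localization, \emph{Russian J. Math. Phys.}, \textbf{3} (1) pp.3--24, 1995.

\bibitem{BGL} Bravyi,~S., Gosset,~D., and Liu,~Y. How to simulate quantum measurement without computing marginals, \emph{Phys. Rev. Lett.}, \textbf{128} 220503, 2022.

\bibitem{vdB} van den Berg,~J. A uniqueness condition for Gibbs measures, with application to the 2-dimensional Ising antiferromagnet, \emph{Commun. Math. Phys.}, \textbf{152} pp.161--166, 1993.

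\bibitem{Mo} Moitra,~A. Approximate counting, the Lov\'asz local lemma, and inference in graphical models, \emph{J. ACM}, \textbf{66} (2), Article 10, 2019.

\bibitem{BFPP} Benoist,~T., Fraas,~M., Pautrat,~Y., and Pellegrini,~C. Invariant measure for quantum trajectories, \emph{Probab. Theory Relat. Fields}, \textbf{174} pp.307--334, 2019.

\end{thebibliography}
\end{document}
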